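\documentclass[a4paper,12pt]{article}
\usepackage{amsmath, amssymb, amsthm, geometry, enumitem}
\usepackage{hyperref}

\newcommand{\on}[1]{\operatorname{#1}}
\newcommand{\bb}[1]{{\mathbb{#1}}}
\newcommand{\ca}[1]{{\mathcal{#1}}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\av}[1]{\langle#1\rangle}
\newcommand{\hh}{\hat{h}}
\newcommand{\ep}{\epsilon_v}
\newcommand{\Res}{\on{Res}}
\newcommand{\dist}{\on{dist}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\title{Tate's theorem for subvarieties in families of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

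\begin{document}
\maketitle

\begin{abstract}
By a theorem of Tate and its extensions, the N\'eron--Tate height of a point moving in a one-parameter family of abelian varieties is a Weil height on the base, up to a bounded error. We prove the same for subvarieties of any dimension. For subvarieties in an arbitrary family of polarised dynamical systems, we show that the error is bounded above and is $o(\log h)$. The estimate previously available in this generality was $o(h)$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $B$ be a smooth projective curve over a number field $K$, and let $P$ be a point of an abelian variety over $K(B)$. The N\'eron--Tate height of the specialisation $P_t$ is defined by a separate limit in each fibre, but it depends very regularly on $t$. Silverman \cite{Sil83} found its order of growth. For elliptic curves Tate \cite{Tate} proved that it differs from a Weil height on $B$ by a bounded function. This was extended to abelian varieties through work of Lang \cite{Lang}, Call \cite{Call} and Green \cite{Green}; another approach is given in \cite{BHdJ}.

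Subvarieties of positive dimension also have canonical heights, defined by Philippon \cite{Phi} and Zhang \cite{Zha}. These are the heights which govern the Bogomolov conjecture. The analogue of Silverman's theorem is known for them, even in the setting of polarised dynamical systems. Namely, if $h$ is a Weil height on $B$ for a divisor of degree one, then
\begin{equation}\label{eq:known}
\hh(X_t) = \hh(X)\,h(t) + o(h(t)),
\end{equation}
where $\hh(X)$ is the canonical height over the function field. This is proved by Gauthier and Vigny \cite{GV}, and it also follows from the theory of Yuan and Zhang \cite{YZ}; see \cite{IngDiv} for divisors in projective space.

As far as we know, the analogue of Tate's theorem has remained open. For theta divisors, and for curves in their jacobians, the height can be written in terms of invariants whose degenerations have been studied individually (see \cite{dJS}, \cite{Wilms}). A general subvariety admits no such formula, and its archimedean local height is an integral over the degenerating variety $X_t$. Our first result settles the question.

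\begin{theorem}\label{thm:abelian}
Let $A$ be an abelian variety over $K(B)$ with a symmetric ample line bundle, and let $X \subseteq A$ be a subvariety. There is an $\bb R$-divisor $D$ on $B$, of degree $\hh(X)$, such that
\begin{equation*}
\hh(X_t) = h_D(t) + O(1)
\end{equation*}
for all but finitely many $t \in B(\bar K)$.
\end{theorem}

We make no assumption on the singularities of $X$ or on the bad fibres of $A$, and the bound does not depend on the degree of $t$. We will also see that the local error terms extend continuously over the bad fibres.

Most of the argument does not use the group law. A \emph{polarised dynamical system} is a projective variety $V$ with an endomorphism $f$ and an ample line bundle $L$, such that $f^*L \cong L^{\otimes d}$ for some integer $d \ge 2$.

\begin{theorem}\label{thm:dynamical}
Let $(V,f,L)$ be a polarised dynamical system over $K(B)$, and let $X \subseteq V$ be a subvariety. There is an $\bb R$-divisor $D$ on $B$, of degree $\hh(X)$, such that $\hh(X_t) - h_D(t)$ is bounded above, and
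\begin{equation*}
\hh(X_t) = h_D(t) + o(\log h(t)) \qquad \text{as } h(t) \to \infty .
\end{equation*}
\end{theorem}

We do not know whether the error in Theorem \ref{thm:dynamical} is always bounded. When $X$ is a point, \eqref{eq:known} is due to Call and Silverman \cite{CS}, and Ingram \cite{IngPol} improved its error term to $O(h^{2/3})$. Bounded errors for points have been obtained in particular cases, for example in \cite{IngPoly} and \cite{DM}. Theorem \ref{thm:dynamical} applies in every dimension. For instance, applied to the components of the critical divisor, it describes the variation of the critical height in any one-parameter family of endomorphisms of $\bb P^N$.

A Weil height for a divisor of degree zero is $O(\sqrt h)$, and is bounded if $B = \bb P^1$. Together with Schanuel's theorem, this gives the following.

\begin{corollary}
For every polarised dynamical system and every subvariety, the error term in \eqref{eq:known} can be replaced by $O(\sqrt{h(t)})$. If $B = \bb P^1$ it can be replaced by $o(\log h(t))$, and by $O(1)$ for a subvariety of an abelian variety. In this last case, if $\hh(X) > 0$, then
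\begin{equation*}
\#\{t \in \bb P^1(K) : \hh(X_t) \le T\} \asymp \exp\bigl(2[K:\bb Q]\,T/\hh(X)\bigr) \qquad \text{as } T \to \infty.
\end{equation*}
\end{corollary}

We now outline the proof. In Section \ref{sec:decomposing} we use the Chow forms of the iterates of $X_t$ to write $\hh(X_t)$ as $h_D(t)$ plus a sum of local error terms. These matter only in small discs about the bad fibres. In Section \ref{sec:above} the maximum principle bounds them from above. The product formula then shows that their suprema over arbitrarily small discs are not too negative.

The difficulty is that an error term could still be very negative on a tiny set. In Section \ref{sec:nearby} we put a lower bound on the size of such a set. If the error is very negative at a point at distance $e^{-y}$ from a bad fibre, then it remains so on a disc about that point of radius roughly $e^{-Cy\log y}$. For abelian varieties the group law improves this radius to $e^{-Cy}$. In Section \ref{sec:proof} the three circles theorem turns these radii into the two theorems.

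The use of Chow forms follows Philippon \cite{Phi}. Our use of the product formula is an elementary substitute for the nefness of the adelic line bundles of \cite{YZ}. Some arithmetic input is necessary here: for families of rational maps with arbitrary complex coefficients, DeMarco and Okuyama \cite{DO} show that the local error can be unbounded.

\subsection{Conventions}

For a place $v$ of $K$, we write $\bb C_v$ for the completed algebraic closure of $K_v$. Its absolute value extends a standard one on $\bb Q$, and $n_v = [K_v:\bb Q_v]/[K:\bb Q]$. Vectors carry the maximum norm. Heights are absolute and logarithmic, and we normalise $h$ so that $h \ge 2$. We freely replace $K$ by a finite extension, and divisors on $B$ are taken over $\bar K$.

Let $U \subseteq B$ be open, and let $\phi = (\phi_v)_v$ be a family of functions $\phi_v\colon U(\bb C_v) \to \bb R$. For $t \in U(\bar K)$ we put
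\begin{equation*}
\av{\phi}(t) = \sum_v \frac{n_v}{[K(t):K]} \sum_{\sigma\colon K(t) \to \bb C_v} \phi_v(\sigma t),
\end{equation*}
where $\sigma$ runs over the $K$-embeddings.

We fix a finite set $\Sigma$ of places containing the archimedean ones, which will be enlarged finitely many times. We put $\ep = 1$ if $v \in \Sigma$, and $\ep = 0$ otherwise. The letter $C$ denotes a positive constant which may change from line to line. These constants, and those implicit in $O(\cdot)$, depend only on the family. In particular they are independent of the place, of the point of the base, and of the number of iterations.

\section{Decomposing the canonical height}\label{sec:decomposing}

\subsection{Setting up the family}

Let $(V,f,L)$ and $X$ be as in Theorem \ref{thm:dynamical}. By the \emph{abelian case} we mean that $V$ is an abelian variety, $L$ is symmetric, $f = [2]$ and $d = 4$.

Replacing $L$ by a power multiplies all the canonical heights in question by the same constant. We may therefore assume that $L$ embeds $V$ in $\bb P^N$, and that $f$ is given by a tuple $F = (F_0, \ldots, F_N)$ of forms of degree $d$ with no common zero on $V$. We write $F^{(n)}$ for its $n$th iterate, $r$ for the dimension of $X$, and $\Delta$ for its degree.

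Choose a dense affine open $U \subset B$ over which all of this spreads out. Thus $X \subseteq V \subseteq \bb P^N_U$ are closed subschemes, flat over $U$ with equidimensional fibres. The forms $F_i$ have coefficients in $\ca O(U)$, have no common zero on $V$, and map $V$ to itself. Removing finitely many points from $U$ does not affect the theorems. We will do so a few more times, always for reasons depending only on the generic fibre, and we regard these as having been done at the outset.

Choose $\xi \in K(B)$ whose set of poles is exactly $B \setminus U$, and put
\begin{equation*}
\Lambda_v(t) = \log^+\abs{\xi(t)}_v + \ep \qquad (t \in U(\bb C_v)).
\end{equation*}
Then $\av{\Lambda} = O(h)$. Any given $g \in \ca O(U)$ is integral over $K[\xi]$, so $\log^+\abs{g(t)}_v = O(\Lambda_v(t))$ once $\Sigma$ is large enough.

\begin{lemma}\label{lem:null}
Let $W \subseteq \bb P^N_U$ be closed, and let $G$ be a finite tuple of forms over $\ca O(U)$ with no common zero on $W$. Then $\log\norm{G_t(x)} = O(\Lambda_v(t))$ for all vectors $x$ of norm $1$ representing points of $W_t(\bb C_v)$.
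\end{lemma}
\begin{proof}
The upper bound follows from the bound on the coefficients. By the Nullstellensatz, a power of each coordinate lies in the ideal generated by $G$ and the equations of $W$. Evaluating these identities at $x$ gives the lower bound.
\end{proof}

For a non-zero vector $x$ lying over $V_t$, put $\gamma_n(x) = d^{-n}\log\norm{F_t^{(n)}(x)}$. Lemma \ref{lem:null} for $G = F$ gives
\begin{equation}\label{eq:gamma}
\gamma_{n+1}(x) - \gamma_n(x) = O(d^{-n}\Lambda_v(t)).
\end{equation}

\subsection{Local heights via resultants}

Shrinking $U$, we trivialise the Deligne pairing of $r+1$ copies of $\ca O(1)$ on $X/U$. Pairing forms $P_0, \ldots, P_r$ of positive degrees $\delta_0, \ldots, \delta_r$ then gives a number, the \emph{resultant} $\Res_t(P_0, \ldots, P_r)$ of these forms on $X_t$. We need the following standard properties (see \cite{Elkik}).
\begin{enumerate}[label=(R\arabic*)]
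\item The resultant is a polynomial over $\ca O(U)$ in the coefficients of the $P_i$. It is homogeneous of degree $\Delta\prod_{j \ne i}\delta_j$ in those of $P_i$. It vanishes exactly when the $P_i$ have a common zero on $X_t$, and on linear forms it is a Chow form of the cycle $X_t$.
\item Suppose that $P_1, \ldots, P_r$ cut out a finite subscheme of $X_t$, and put $s = \Delta\delta_1\cdots\delta_r$. The points of the intersection cycle can be represented by vectors $p_1, \ldots, p_s$ such that
\begin{equation*}
\Res_t(P, P_1, \ldots, P_r) = \pm\prod_{j=1}^s P(p_j)
\end{equation*}
for all forms $P$ of positive degree. The same holds for each of the other arguments.
\end{enumerate}
We also use the lemmas of Gauss and Gelfond \cite[\S1.6]{BG}, in the following form. For non-zero vectors $a_1, \ldots, a_s$ with at most $N+1$ coordinates,
\begin{equation}\label{eq:gelfond}
\log\sup_{\norm u \le 1}\prod_{j=1}^s\abs{u\cdot a_j} = \sum_{j=1}^s\log\norm{a_j} + O(s\ep).
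\end{equation}

Let $u = (u_0, \ldots, u_r)$ consist of $r+1$ groups of $N+1$ variables, and define
\begin{equation*}
\Phi_n(t;u) = \Res_t\bigl(u_0\cdot F_t^{(n)}, \ldots, u_r\cdot F_t^{(n)}\bigr) \in \ca O(U)[u].
\end{equation*}
For every $t$, this is a Chow form of the cycle $(f_t^n)_*X_t$. In particular it is non-zero, and it is homogeneous in $u$ of total degree $(r+1)\Delta d^{nr}$. Put
\begin{equation*}
\norm{\Phi_n(t)} = \sup_{\norm u \le 1}\abs{\Phi_n(t;u)}, \qquad E_{n,v}(t) = d^{-n(r+1)}\log\norm{\Phi_n(t)}.
\end{equation*}
The supremum is attained. It is at least the absolute value of each coefficient, and at a finite place it is the Gauss norm.

\begin{proposition}\label{prop:converge}
The functions $E_{n,v}$ converge to a function $E_v$ on $U(\bb C_v)$, and
\begin{equation*}
E_{n,v} = O(\Lambda_v), \qquad E_v - E_{n,v} = O(d^{-n}\Lambda_v).
\end{equation*}
\end{proposition}
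\begin{proof}
The coefficients of $\Phi_0$ generate the unit ideal of $\ca O(U)$, so $E_{0,v} = O(\Lambda_v)$. It remains to show that $E_{n+1,v} - E_{n,v} = O(d^{-n}\Lambda_v)$. Consider the quantities
\begin{equation}\label{eq:mixed}
d^{-(k_0 + \cdots + k_r)}\log\sup_{\norm u \le 1}\abs{\Res_t(u_0\cdot F_t^{(k_0)}, \ldots, u_r\cdot F_t^{(k_r)})}
\end{equation}
with $k_i \in \{n, n+1\}$. We raise the $k_i$ from $n$ to $n+1$ one at a time, and by symmetry it suffices to treat $k_0$.

Fix $u_1, \ldots, u_r$, and put $P_i = u_i\cdot F_t^{(k_i)}$. If these forms do not cut out a finite subscheme of $X_t$, then the resultant vanishes for every choice of its first argument, and we may ignore them. Otherwise (R2) and \eqref{eq:gelfond} give
\begin{equation*}
d^{-k_0}\log\sup_{\norm{u_0} \le 1}\abs{\Res_t(u_0\cdot F_t^{(k_0)}, P_1, \ldots, P_r)} = \sum_{j=1}^s\gamma_{k_0}(p_j) + O(s\,d^{-k_0}\ep).
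\end{equation*}
Here $s = \Delta d^{k_1 + \cdots + k_r}$, and the $p_j$ do not depend on $k_0$. By \eqref{eq:gamma}, raising $k_0$ changes the left side by $O(s\,d^{-n}\Lambda_v)$. Now divide by $d^{k_1 + \cdots + k_r}$ and take the supremum over $u_1, \ldots, u_r$. We find that \eqref{eq:mixed} changes by $O(d^{-n}\Lambda_v)$.
\end{proof}

The \emph{canonical height} $\hh(X_t)$ is the limit of $d^{-n(r+1)}$ times the height of a Chow form of $(f_t^n)_*X_t$. The usual heights of a Chow form differ from each other by at most a constant times its degree, so they all give the same limit. Dividing by the constant $(r+1)\Delta$ gives the normalisation of \cite{Zha}. By Proposition \ref{prop:converge},
\begin{equation}\label{eq:global}
\hh(X_t) = \av{E}(t) \qquad (t \in U(\bar K)).
\end{equation}

\subsection{The divisor and the error term}

We may assume that the points of $B \setminus U$ are $K$-rational. For such a point $b$, let $\on{ord}_b\Phi_n$ be the smallest order at $b$ of a coefficient of $\Phi_n$, and put
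\begin{equation*}
a_{b,n} = -d^{-n(r+1)}\on{ord}_b\Phi_n .
\end{equation*}
The proof of Proposition \ref{prop:converge} applies equally to the absolute value $e^{-\on{ord}_b}$ on $K(B)$, with $t$ the generic point and with $\ep$ replaced by $0$. It shows that $a_{b,n} = a_b + O(d^{-n})$ for some $a_b \in \bb R$. We define
\begin{equation*}
D = \sum_{b \in B \setminus U} a_b\,[b].
\end{equation*}
The coefficients of $\Phi_n$ have no poles and no common zeros on $U$. Hence $-\sum_b\on{ord}_b\Phi_n$ is the height of $f^n_*X$ over the function field, and so $\deg D = \hh(X)$.

For each $b$, choose $g_b \in K(B)$ with a pole of order $k_b > 0$ at $b$ and no other pole. Put $\lambda_{b,v} = k_b^{-1}\log^+\abs{g_b}_v$. We can then take $h_D = \sum_b a_b\av{\lambda_b}$ as our Weil height.

\begin{definition}
The \emph{local error term} at $v$ is the function $\on{err}_v = E_v - \sum_b a_b\lambda_{b,v}$ on $U(\bb C_v)$.
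\end{definition}

By \eqref{eq:global} we have
\begin{equation}\label{eq:decomposition}
\hh(X_t) = h_D(t) + \av{\on{err}}(t).
\end{equation}

\section{Bounding the error term from above}\label{sec:above}

\subsection{Discs about the boundary}

After enlarging $K$, we can choose at each $b \in B \setminus U$ a formal uniformiser $z$ such that $\xi = z^{-m_b}$ for some $m_b \ge 1$. Every element of $\ca O(U)$ then has a Laurent expansion in $z$ which is algebraic over $K(z)$.

\begin{lemma}\label{lem:discs}
After enlarging $\Sigma$, there is a constant $0 < R \le 1/4$ such that the following hold with $R_v = R^{\ep}$.
\begin{enumerate}[label=$(\alph*)$]
\item The expansions at $b$ of all elements of $\ca O(U)$ converge for $0 < \abs z_v < R_v$. They therefore define a point $\theta_b(z) \in U(\bb C_v)$.
\item Put $y = -\log\abs z_v$. At the point $\theta_b(z)$ we have $\Lambda_v = O(y)$ and $\lambda_{b,v} = y + O(\ep)$, while $\lambda_{b',v} = O(\ep)$ for $b' \ne b$.
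\item If $t \in U(\bb C_v)$ is not of the form $\theta_b(z)$ with $\abs z_v < R_v^3$, then $\Lambda_v(t) = O(\ep)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a finite set of non-zero generators of $\ca O(U)$ which includes the $g_b$. By Eisenstein's theorem \cite[\S11.4]{BG}, their expansions have positive radius of convergence at every place, and have integral coefficients at almost every place. Their leading coefficients are units at almost every place. This gives $(a)$ and $(b)$.

Suppose that $\abs{\xi(t)}_v > R_v^{-3m_b}$ for all $b$. For $g \in \ca O(U)$, the characteristic polynomial of $g$ over $K[\xi]$ specialises at $\xi(t)$ to
\begin{equation*}
\prod_b\ \prod_{z^{-m_b} = \xi(t)}\bigl(T - g(\theta_b(z))\bigr).
\end{equation*}
It has $g(t)$ as a root. As this holds for every $g$, the point $t$ is one of the points $\theta_b(z)$ in the product. This gives $(c)$.
\end{proof}

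For $0 < \abs z_v < R_v$, define
\begin{equation*}
\psi_{b,v}(z) = E_v(\theta_b(z)) + a_b\log\abs z_v .
\end{equation*}
Lemma \ref{lem:discs} shows that
\begin{equation}\label{eq:reduction}
\on{err}_v(t) =
\begin{cases}
\psi_{b,v}(z) + O(\ep) & \text{if } t = \theta_b(z) \text{ with } \abs z_v < R_v^3,\\
O(\ep) & \text{if $t$ is not of this form.}
\end{cases}
\end{equation}
So it is enough to study the functions $\psi_{b,v}$. We fix $b$ and drop it from the notation.

\subsection{The maximum principle and the product formula}

For $\varrho < R_v$ in the value group of $\bb C_v$, put $S_v(\varrho) = \sup_{\abs z = \varrho}\psi_v(z)$.

\begin{proposition}\label{prop:above}
The function $S_v$ is non-decreasing, and there is a constant $M$ such that $S_v \le M\ep$ for all $v$. The limit $s_v = \lim_{\varrho \to 0}S_v(\varrho)$ is finite, and the numbers $\beta_v = M\ep - s_v \ge 0$ satisfy
\begin{equation*}
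\sum_v n_v\beta_v < \infty .
\end{equation*}
\end{proposition}
\begin{proof}
Put $\Psi_n(z;u) = z^{-\on{ord}_b\Phi_n}\,\Phi_n(\theta(z);u)$. This is analytic in $z$ on the whole disc $\abs z < R_v$. Its value $\Psi_n(0;u)$ is a non-zero polynomial over $K$ which does not depend on $v$. Put
\begin{equation*}
\psi_{n,v}(z) = d^{-n(r+1)}\log\sup_{\norm u \le 1}\abs{\Psi_n(z;u)} .
\end{equation*}
For $z \ne 0$ this equals $E_{n,v}(\theta(z)) + a_{b,n}\log\abs z$. Writing $y = -\log\abs z$, Proposition \ref{prop:converge} gives
\begin{equation}\label{eq:psi_n}
\psi_{n,v}(z) = O(y), \qquad \psi_v(z) - \psi_{n,v}(z) = O(d^{-n}y).
\end{equation}

Apply the maximum principle for each fixed $u$. It shows that the supremum of $\psi_{n,v}$ over the disc $\abs z \le \varrho$ equals its supremum over the circle $\abs z = \varrho$. By \eqref{eq:psi_n} we deduce that
\begin{equation}\label{eq:sup_limit}
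S_v(\varrho) = \lim_{n \to \infty}\ \sup_{\abs z \le \varrho}\psi_{n,v}(z),
\end{equation}
so $S_v$ is non-decreasing. Letting $\varrho$ tend to $R_v$ in the first estimate of \eqref{eq:psi_n}, we also find that $\psi_{n,v} \le C\log(1/R_v)$ on the whole disc. This bound has the form $M\ep$.

The product formula, applied to a non-zero coefficient of $\Psi_n(0;u)$, gives $\sum_v n_v\psi_{n,v}(0) \ge 0$. Hence
\begin{equation*}
\sum_v n_v\bigl(M\ep - \psi_{n,v}(0)\bigr) \le M\sum_{v \in \Sigma}n_v ,
\end{equation*}
and every term on the left is non-negative. By \eqref{eq:sup_limit} we have $s_v \ge \limsup_n\psi_{n,v}(0)$. Fatou's lemma now gives $\sum_v n_v\beta_v \le M\sum_{v \in \Sigma}n_v$.
\end{proof}

We will use the notation
\begin{equation*}
\alpha_v(y) = S_v(e^{-y/3}) - s_v .
\end{equation*}
Thus $0 \le \alpha_v(y) \le \beta_v$, and $\alpha_v(y)$ decreases to $0$ as $y \to \infty$.

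\section{Comparing nearby fibres}\label{sec:nearby}

Throughout this section we fix a place $v$ and a point $z_0$ with $\abs{z_0} = e^{-y} < R_v^3$. Note that $y > 0$ and $y \ge \ep$. We write $\bb D$ for the disc $\abs{z - z_0} \le e^{-2y}$. The letters $z$, $z'$ denote points of $\bb D$, and we put $t = \theta(z)$ and $t' = \theta(z')$.

We have $\Lambda_v = O(y)$ on $\bb D$. The same holds on the open disc about $z_0$ of radius $2^{-\ep}\abs{z_0}$. So for any given $g \in \ca O(U)$, the Cauchy estimates give
\begin{equation}\label{eq:cauchy}
\abs{g(t) - g(t')} \le e^{Cy}\abs{z - z'} .
\end{equation}

For $x, x' \in \bb P^N(\bb C_v)$, let $\dist(x,x')$ be the least distance between representatives of norm $1$. This is at most $2^{\ep}$. For non-zero vectors $p$, $p'$ we have
\begin{equation}\label{eq:dist}
\dist([p],[p']) \le 2^{\ep}\,\norm{p - p'}/\norm p .
\end{equation}
Since $2^{\ep} \le e^y$, an estimate of the form $\dist(x,x') \le e^{Cy}\eta$ holds trivially whenever $\eta \ge e^{-O(y)}$. We will use this without further comment.

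\subsection{Moving points between fibres}

\begin{lemma}\label{lem:lipschitz}
Let $W \subseteq \bb P^N_U$ be closed, and let $g$ be a $U$-morphism from $W$ to a projective space. For $x \in W_t$ and $x' \in W_{t'}$,
\begin{equation*}
\dist(g_t(x), g_{t'}(x')) \le e^{Cy}\max\bigl(\dist(x,x'), \abs{z - z'}\bigr).
\end{equation*}
\end{lemma}
\begin{proof}
Write $\delta$ for the maximum on the right. The morphism $g$ is given by finitely many tuples of forms. Each of these represents $g$ wherever it does not vanish, and together they have no common zero on $W$. Take representatives of $x$ and $x'$ of norm $1$ which realise their distance. By Lemma \ref{lem:null}, one of the tuples $G$ satisfies $\norm{G_t(x)} \ge e^{-Cy}$. By \eqref{eq:cauchy} we have $\norm{G_t(x) - G_{t'}(x')} \le e^{Cy}\delta$. If $G_{t'}(x') = 0$ then $\delta \ge e^{-2Cy}$, and there is nothing to prove. Otherwise we apply \eqref{eq:dist}.
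\end{proof}

Through the Segre embedding, the lemma also applies to morphisms from $W \times_U W$.

\begin{lemma}\label{lem:approx}
Let $W$ be either $X$ or $V$. For every $x \in W_t$ there is a point $x' \in W_{t'}$ with
\begin{equation*}
\dist(x,x') \le e^{Cy}\abs{z - z'}^{1/\deg W}.
\end{equation*}
\end{lemma}
\begin{proof}
We treat $W = X$; for $V$ one uses the resultant on $V$ in the same way. Shrinking $U$, we can choose linear forms $\pi_0, \ldots, \pi_r$ over $K$ with no common zero on $X$. Their resultant is a unit in $\ca O(U)$. Represent $x$ by a vector of norm $1$, and number the $\pi_i$ so that $\abs{\pi_0(x)}$ is largest. For $1 \le i \le r$ put
\begin{equation*}
H_i = \pi_i - \frac{\pi_i(x)}{\pi_0(x)}\,\pi_0 .
\end{equation*}
A Chow form is unchanged when a multiple of one argument is added to another. So
\begin{equation*}
\abs{\Res_{t'}(\pi_0, H_1, \ldots, H_r)} = \abs{\Res_{t'}(\pi_0, \ldots, \pi_r)} \ge e^{-Cy}.
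\end{equation*}
In particular the $H_i$ cut out a finite subscheme of $X_{t'}$. The vectors $p_1, \ldots, p_\Delta$ provided by (R2) then satisfy $\prod_j\norm{p_j} \ge e^{-Cy}$.

Choose a coordinate with $\abs{x_k} = 1$, and put $q_j = p_j - (p_{j,k}/x_k)\,x$. Given a vector $w$ with $\norm w \le 1$, consider the linear form $\ell(p) = w\cdot\bigl(p - (p_k/x_k)x\bigr)$. It vanishes at $x$, as do the $H_i$, so $\Res_t(\ell, H_1, \ldots, H_r) = 0$. Hence by \eqref{eq:cauchy},
\begin{equation*}
\prod_j\abs{w\cdot q_j} = \abs{\Res_{t'}(\ell, H_1, \ldots, H_r)} \le e^{Cy}\abs{z - z'} .
\end{equation*}
If some $q_j$ is zero then $x \in X_{t'}$, and we are done. Otherwise \eqref{eq:gelfond} gives
\begin{equation*}
\prod_j\frac{\norm{q_j}}{\norm{p_j}} \le e^{Cy}\abs{z - z'}.
\end{equation*}
Finally $\dist(x,[p_j]) \le 2^{\ep}\norm{q_j}/\norm{p_j}$. This is \eqref{eq:dist} if $p_{j,k} \ne 0$, and is trivial if $p_{j,k} = 0$. We take $x'$ to be the point $[p_j]$ closest to $x$.
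\end{proof}

\subsection{Separation of orbits}

The next lemma contains the only difference between the proofs of the two theorems. For an integer $m \ge 1$, put
\begin{equation*}
Y_m =
\begin{cases}
y + m\ep & \text{in the abelian case,}\\
my & \text{in general.}
\end{cases}
\end{equation*}
In both cases $Y_m \ge y$ and $Y_m \ge m\ep$.

\begin{lemma}\label{lem:orbits}
Let $x \in V_t$ and $x' \in V_{t'}$, and suppose that $\dist(x,x')$ and $\abs{z - z'}$ are at most $\delta$. Then for all $m \ge 1$,
\begin{equation*}
\dist\bigl(f_t^m(x), f_{t'}^m(x')\bigr) \le e^{CY_m}\,\delta^{1/C}.
\end{equation*}
\end{lemma}
\begin{proof}
We may assume that $\delta \le 1$. In general we simply apply Lemma \ref{lem:lipschitz} to $f$ a total of $m$ times. In the abelian case we must avoid losing a factor $e^{Cy}$ at each iteration.

\emph{Step 1: addition near the origin.} After a linear change of coordinates, and after shrinking $U$, the zero section is $o = [1:0:\cdots:0]$. Let $w = (x_1/x_0, \ldots, x_N/x_0)$ be the affine coordinates about $o$. For points $p$ with $\dist(p,o) < 2^{-\ep}$, the quantities $\norm{w(p)}$ and $\dist(p,o)$ agree up to a factor $2^{\ep}$.

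Near $(o,o)$ the group law has the form $w_i(p+q) = G_i/G_0$. Here the $G_i$ are polynomials in $w(p)$ and $w(q)$, and $G_0$ has constant term $1$. The differential of the group law at $(o,o)$ is addition. So on $V \times V$ the function $G_i - (w_i(p) + w_i(q))G_0$ agrees with a polynomial having no constant or linear terms. Shrinking $U$, all of this holds over $\ca O(U)$.

It follows that there is a constant $C_0$ with the following property. If $p, q \in V_{t'}$ satisfy $\norm{w(p)}, \norm{w(q)} \le \eta \le e^{-C_0y}$, then $\norm{w(p+q) - w(p) - w(q)} \le e^{C_0y}\eta^2 \le \eta$. In particular
\begin{equation}\label{eq:addition}
\norm{w(p+q)} \le 3^{\ep}\eta .
\end{equation}

\emph{Step 2: following the orbit of $x$ in the other fibre.} Put $x_j = [2^j]x \in V_t$ and $x'_0 = x'$. For $j \ge 1$, use Lemma \ref{lem:approx} to choose $x'_j \in V_{t'}$ close to $x_j$. Then $\dist(x_j,x'_j) \le e^{Cy}\delta^{1/\deg V}$ for all $j \ge 0$. Define points of $V_{t'}$ by
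\begin{equation*}
c_j = [2]x'_j - x'_{j+1}, \qquad q_j = [2^j]x' - x'_j .
\end{equation*}
They satisfy $q_0 = o$ and $q_{j+1} = (q_j + q_j) + c_j$.

Apply Lemma \ref{lem:lipschitz} to the morphism $(p,q) \mapsto [2]p - q$, which sends $(x_j, x_{j+1})$ to $o$. We obtain $\dist(c_j,o) \le 2^{-\ep}\eta$, where $\eta = e^{Cy}\delta^{1/\deg V}$ with $C$ independent of $j$. We may assume that $9^{m\ep}\eta \le e^{-C_0y}$, since otherwise the lemma holds trivially. Then $\norm{w(c_j)} \le \eta$. By induction, using \eqref{eq:addition} twice at each step, we get
\begin{equation*}
\norm{w(q_j)} \le 9^{j\ep}\eta \qquad (0 \le j \le m).
\end{equation*}
Finally $[2^m]x' = x'_m + q_m$ and $[2^m]x = x_m + o$. One more application of Lemma \ref{lem:lipschitz}, this time to the group law, bounds the distance between these points by $e^{Cy}9^{m\ep}\delta^{1/\deg V}$.
\end{proof}

\subsection{Variation of the local height on a small disc}

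\begin{proposition}\label{prop:small_disc}
There is a constant $C_1 \ge 4$ such that for all $m \ge 1$ and all $z_1$ with $\abs{z_1 - z_0} \le e^{-C_1Y_m}$,
\begin{equation*}
\psi_v(z_1) \le \psi_v(z_0) + C\bigl(d^{-m}y + \ep e^{-y}\bigr).
\end{equation*}
\end{proposition}
\begin{proof}
Put $\rho = e^{-C_1Y_m/2} \le e^{-2y}$, so that $\abs{z_1 - z_0} \le \rho^2$. Write $t_i = \theta(z_i)$. Choose $u$ with $\norm u \le 1$ and $\abs{\Phi_m(t_1;u)} = \norm{\Phi_m(t_1)}$.

\emph{Step 1: the Chow form at $t_1$ has no zero near $u$.} Let $T = (r+1)\Delta d^{mr}$ be the total degree of $\Phi_m$, and put $\kappa = (4T)^{-\ep}$. We claim that
\begin{equation}\label{eq:bernstein}
\Phi_m(t_1;u') \ne 0 \qquad \text{whenever } \norm{u' - u} < \kappa .
\end{equation}
At a finite place this follows from the ultrametric inequality. At an archimedean place, homogeneity gives $\abs{\Phi_m(t_1;\cdot)} \le 3\norm{\Phi_m(t_1)}$ on the polydisc of radius $1 + 1/T$. The Schwarz lemma then gives
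\begin{equation*}
\abs{\Phi_m(t_1;u') - \Phi_m(t_1;u)} \le 4T\,\norm{u' - u}\,\norm{\Phi_m(t_1)} < \abs{\Phi_m(t_1;u)} .
\end{equation*}

\emph{Step 2: the function $z \mapsto \Phi_m(\theta(z);u)$ has no zero with $\abs{z - z_0} \le \rho$.} Suppose that $z$ is such a zero, and put $t = \theta(z)$. By (R1) there is a point $x \in X_t$ such that $q = f_t^m(x)$ satisfies $u_i\cdot q = 0$ for all $i$. Lemmas \ref{lem:approx} and \ref{lem:orbits} give a point $x' \in X_{t_1}$ such that $q' = f_{t_1}^m(x')$ satisfies
\begin{equation*}
\dist(q,q') \le e^{CY_m}\rho^{1/C},
\end{equation*}
with $C$ independent of $C_1$. Now $\log(1/\kappa) = O(m\ep) = O(Y_m)$, and $Y_m > 0$. So if $C_1$ is large enough, this distance is strictly less than $(N+1)^{-\ep}\kappa$.

Represent $q'$ by a vector of norm $1$. Then $\abs{u_i\cdot q'} < \kappa$ for all $i$. In each $u_i$, alter one coordinate at which $q'$ has absolute value $1$, so as to obtain $u'_i$ with $u'_i\cdot q' = 0$. Then $\norm{u' - u} < \kappa$, and $\Phi_m(t_1;u') = 0$ by (R1). This contradicts \eqref{eq:bernstein}.

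\emph{Step 3: comparing the values at $z_0$ and $z_1$.} Put $\phi(z) = d^{-m(r+1)}\log\abs{\Phi_m(\theta(z);u)}$. Then
\begin{equation*}
\phi(z_1) = E_{m,v}(t_1), \qquad \phi(z_0) \le E_{m,v}(t_0).
\end{equation*}
At a finite place, an analytic function without zeros on a disc has constant absolute value. So $\phi(z_1) = \phi(z_0)$ by Step 2.

At an archimedean place, Step 2 shows that $\phi$ is harmonic on $\abs{z - z_0} < \rho$. By Proposition \ref{prop:converge} we have $\phi < Cy$ there, and $\phi(z_1) \ge -Cy$. Harnack's inequality for the positive function $Cy - \phi$ gives
\begin{equation*}
\phi(z_1) - \phi(z_0) \le \frac{2\rho}{1 - \rho}\,\bigl(Cy - \phi(z_1)\bigr) = O(y\rho) = O(e^{-y}).
\end{equation*}

In both cases $E_{m,v}(t_1) \le E_{m,v}(t_0) + C\ep e^{-y}$. Replacing $E_{m,v}$ by $E_v$ costs $O(d^{-m}y)$, and $\log\abs{z_1/z_0} = O(\ep e^{-y})$. The proposition follows.
\end{proof}

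\section{Proof of the main theorems}\label{sec:proof}

\begin{proposition}\label{prop:key}
Let $\abs{z_0}_v = e^{-y} < R_v^3$, and let $m \ge 1$. Then
\begin{equation*}
-C\Bigl(\frac{Y_m}{y}\,\alpha_v(y) + d^{-m}y + \ep e^{-y}\Bigr) \le \psi_v(z_0) - s_v \le \alpha_v(y).
\end{equation*}
\end{proposition}
\begin{proof}
The upper bound holds because $S_v$ is non-decreasing. For the lower bound put $Y = C_1Y_m$, and consider the three closed discs about $z_0$ of radii
\begin{equation*}
e^{-Y} < e^{-2y/3} < e^{-y/2}.
\end{equation*}
The middle one contains the disc $\abs z \le e^{-y}$, and the largest is contained in the disc $\abs z \le e^{-y/3}$. At an archimedean place these inclusions use $e^{-y} < 2^{-6}$.

By the three circles theorem, which holds at every place, the logarithm of the supremum of an analytic function over a disc about $z_0$ is a convex function of the logarithm of the radius. A supremum of convex functions is convex, so the supremum of $\psi_{n,v}$ over such a disc has the same property.

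Write $I$ for the supremum of $\psi_v$ over the smallest disc, and put $S^+ = S_v(e^{-y/3})$. We apply convexity to $\psi_{n,v}$ and let $n \to \infty$, using \eqref{eq:psi_n} and \eqref{eq:sup_limit}. This gives
\begin{equation*}
s_v \le S_v(e^{-y}) \le \tau I + (1 - \tau)S^+, \qquad \text{where } \tau = \frac{y/6}{Y - y/2} \ge \frac{y}{6Y}.
\end{equation*}
Since $S^+ = s_v + \alpha_v(y)$, we obtain $I \ge s_v - (6Y/y)\,\alpha_v(y)$. On the other hand, Proposition \ref{prop:small_disc} gives $I \le \psi_v(z_0) + C(d^{-m}y + \ep e^{-y})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abelian}]
We apply Proposition \ref{prop:key} with $d = 4$ and $Y_m = y + m\ep$. If $v \notin \Sigma$ then $Y_m = y$ for every $m$, and we let $m \to \infty$. If $v \in \Sigma$ then $y \ge 1$, and we take $m = \lceil y\rceil$, so that $Y_m \le 3y$ and $4^{-m}y = O(e^{-y})$. In both cases
\begin{equation}\label{eq:abelian_local}
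\abs{\psi_v(z_0) - s_v} \le C\bigl(\alpha_v(y) + \ep e^{-y}\bigr).
\end{equation}
Now $\alpha_v(y) \le \beta_v$ and $\abs{s_v} \le \beta_v + M\ep$. We restore the index $b$ and use \eqref{eq:reduction} to obtain
\begin{equation*}
\sup_{U(\bb C_v)}\abs{\on{err}_v} \le C\Bigl(\ep + \sum_{b \in B \setminus U}\beta_{b,v}\Bigr).
\end{equation*}
By Proposition \ref{prop:above}, the sum over $v$ of these bounds, with weights $n_v$, is finite. So $\av{\on{err}}$ is bounded on $U(\bar K)$, and we conclude by \eqref{eq:decomposition}.
\end{proof}

\begin{remark}
By \eqref{eq:abelian_local}, $\psi_v(z)$ tends to $s_v$ as $z \to 0$. The function $E_v$ is continuous on $U(\bb C_v)$, being a locally uniform limit of continuous functions. So in the abelian case each $\on{err}_v$ extends to a continuous function on $B(\bb C_v)$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:dynamical}]
By Proposition \ref{prop:above} and \eqref{eq:reduction} we have $\on{err}_v \le C\ep$. Hence $\av{\on{err}}$ is bounded above.

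For the lower bound, fix $\eta > 0$. Choose a finite set of places $\Sigma' \supseteq \Sigma$, and then a number $y_0$, such that
\begin{equation*}
\sum_b\sum_{v \notin \Sigma'}n_v\beta_{b,v} < \eta, \qquad \sum_b\sum_{v \in \Sigma'}n_v\sup_{y > y_0}\alpha_{b,v}(y) < \eta .
\end{equation*}
Given $t \in U(\bar K)$, let $m \ge 1$ be the least integer with $d^m \ge \av{\Lambda}(t)$. Then $m = O(\log h(t))$.

By \eqref{eq:reduction}, up to a bounded total error we need only consider the conjugates of $t$ in $U(\bb C_v)$ of the form $\theta_b(z)$ with $\abs z_v = e^{-y} < R_v^3$. For such a conjugate, $y$ is at most the value of $\Lambda_v$ there.

If $v \in \Sigma'$ and $y \le y_0$, we use the bound $\psi_{b,v}(z) = O(y_0)$ from \eqref{eq:psi_n}. The total contribution of these conjugates is bounded in terms of $\eta$. For the other conjugates we use Proposition \ref{prop:key} with $Y_m/y = m$, and sum with the weights defining $\av{\cdot}$. The terms $s_{b,v}$ and $\ep e^{-y}$ contribute $O(1)$. So do the terms $d^{-m}y$, by the choice of $m$. The terms $m\,\alpha_{b,v}(y)$ contribute at most $2m\eta$. Therefore
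\begin{equation*}
\av{\on{err}}(t) \ge -C\eta\log h(t) - C_\eta ,
\end{equation*}
where $C$ is independent of $\eta$, and $C_\eta$ is independent of $t$. Since $\eta$ was arbitrary, the theorem follows from \eqref{eq:decomposition}.
\end{proof}

The logarithm in Theorem \ref{thm:dynamical} comes entirely from the factor $e^{Cmy}$ in Lemma \ref{lem:orbits}. Our proof gives a bounded error for any family in which that lemma holds with $Y_m = y + m\ep$. This condition fails when the multiplier of a periodic point has a pole on $B$, as happens for $x \mapsto x^2 + t$ at $t = \infty$. A bounded error for subvarieties in such families would therefore need a further idea.

\begin{thebibliography}{99}

\bibitem{BHdJ} O. Biesel, D. Holmes and R. de Jong, \emph{N\'eron models and the height jump divisor}, Trans. Amer. Math. Soc. 369 (2017).

\bibitem{BG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine geometry}, Cambridge University Press, 2006.

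\bibitem{Call} G. S. Call, \emph{Local heights on families of abelian varieties}, PhD thesis, Harvard University, 1986.

\bibitem{CS} G. S. Call and J. H. Silverman, \emph{Canonical heights on varieties with morphisms}, Compositio Math. 89 (1993).

\bibitem{DM} L. DeMarco and N. M. Mavraki, \emph{Variation of canonical height for Fatou points on $\bb P^1$}, J. Reine Angew. Math. (2023).

\bibitem{DO} L. DeMarco and Y. Okuyama, \emph{Discontinuity of a degenerating escape rate}, Conform. Geom. Dyn. 22 (2018).

\bibitem{Elkik} R. Elkik, \emph{Fibr\'es d'intersections et int\'egrales de classes de Chern}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).

\bibitem{GV} T. Gauthier and G. Vigny, \emph{Variation of canonical heights of subvarieties for polarized endomorphisms}, preprint, 2023.

\bibitem{Green} W. Green, \emph{Heights in families of abelian varieties}, Duke Math. J. 58 (1989).

\bibitem{IngPoly} P. Ingram, \emph{Variation of the canonical height for a family of polynomials}, J. Reine Angew. Math. 685 (2013).

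\bibitem{IngPol} P. Ingram, \emph{Variation of the canonical height in a family of polarized dynamical systems}, preprint, 2021.

\bibitem{IngDiv} P. Ingram, \emph{Explicit canonical heights for divisors relative to endomorphisms of $\bb P^N$}, preprint, 2022.

\bibitem{dJS} R. de Jong and F. Shokrieh, \emph{Faltings height and N\'eron--Tate height of a theta divisor}, Compositio Math. 158 (2022).

\bibitem{Lang} S. Lang, \emph{Fundamentals of Diophantine geometry}, Springer, 1983.

\bibitem{Phi} P. Philippon, \emph{Sur des hauteurs alternatives I}, Math. Ann. 289 (1991).

\bibitem{Sil83} J. H. Silverman, \emph{Heights and the specialization map for families of abelian varieties}, J. Reine Angew. Math. 342 (1983).

\bibitem{Tate} J. Tate, \emph{Variation of the canonical height of a point depending on a parameter}, Amer. J. Math. 105 (1983).

\bibitem{Wilms} R. Wilms, \emph{Degeneration of Riemann theta functions and of the Zhang--Kawazumi invariant with applications to a uniform Bogomolov conjecture}, preprint, 2021.

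\bibitem{YZ} X. Yuan and S.-W. Zhang, \emph{Adelic line bundles on quasi-projective varieties}, arXiv:2105.13587.

\bibitem{Zha} S.-W. Zhang, \emph{Small points and adelic metrics}, J. Algebraic Geom. 4 (1995).

\end{thebibliography}

\end{document}
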